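\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[The Boltzmann equation in a confining potential]{Nonlinear stability of Maxwellians for the Boltzmann equation in a confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a gas of hard spheres, or of cutoff hard potentials, held in $\R^3$ by an external potential. The potential is arbitrary on a ball and is a sum of power laws outside it; all harmonic traps are included. We prove that the trapped Maxwellians, among them Boltzmann's rotating and time-periodic solutions, are nonlinearly stable. Data which are close to one of them in $L^1$ and have a nearly Maxwellian tail generate a unique global solution, and this solution converges to the Maxwellian with the same conserved quantities. The data may have large amplitude and may vanish on open sets. The collision frequency tends to zero at spatial infinity, and the rate we obtain is algebraic. Its exponent is sharp for the static equilibrium of a radial power law. The proof combines the large-amplitude bootstrap of Duan and Wang with a virial inequality and a quantitative recurrence property of the orbits.
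\end{abstract}

\subjclass[2020]{Primary 35Q20, 76P05; Secondary 35B35, 35B40}
\keywords{Boltzmann equation; confining potential; time-periodic Maxwellian; nonlinear stability; large-amplitude data}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In 1876 Boltzmann \cite{Bo} studied the motions of a gas in an external field which produce no entropy. The $H$-theorem suggests that a trapped gas should approach one of these motions. We prove this for data near any such motion, in a class of traps which contains all harmonic ones. The obstacle is that a trapped gas is almost collisionless far from the center, so that the perturbation theory based on a spectral gap is not available.

\subsection{Boltzmann equation}
The density $F=F(t,x,v)\ge0$, with $x,v\in\R^3$, solves
\begin{equation}\label{BE}
DF:=\partial_tF+v\cdot\nabla_xF-\nabla\phi\cdot\nabla_vF=Q(F,F),\qquad F(0)=F_0.
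\end{equation}
Here $Q(F,G)=Q_+(F,G)-G\,\nu[F]$, where
\[
Q_+(F,G)=\int_{\R^3}\int_{\mathbb S^2}B\,F(v_*')G(v')\dd\omega\dd v_*,\qquad
\nu[F]=\int_{\R^3}\int_{\mathbb S^2}B\,F(v_*)\dd\omega\dd v_*,
\]
and $v'=v-[(v-v_*)\cdot\omega]\omega$, $v_*'=v_*+[(v-v_*)\cdot\omega]\omega$. We assume that
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma B_0\Big(\frac{v-v_*}{|v-v_*|}\cdot\omega\Big),\qquad 0\le\gamma\le1,\qquad 0<B_0(z)\le C|z|\quad(z\ne0),
\end{equation}
with $B_0$ even. Hard spheres correspond to $\gamma=1$ and $B_0(z)=|z|$.

\subsection{Confining potential}
Throughout, $0\le\phi\in C^2(\R^3)$, and there are constants $R_0,\phi_0\ge0$ such that
\begin{equation}\label{trap}
\phi(x)=\phi_0+\sum_{j}\alpha_j|P_jx|^{p_j}\quad\text{for }|x|\ge R_0,\qquad \alpha_j>0,\quad p_j\ge2.
\end{equation}
The sum is finite. The $P_j$ are nonzero orthogonal projections whose ranges span $\R^3$, and any two of these ranges are equal or orthogonal. Examples of such sums are positive definite quadratic forms, $|x|^p$, $|x|^2+|x|^4$ and $\sum_j|x_j|^{p_j}$. No symmetry, convexity or smallness is required for $|x|<R_0$. With $p:=\min_jp_j$ we have
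\begin{equation}\label{growth}
|x|^2+|\nabla\phi|\le C(1+\phi),\qquad x\cdot\nabla\phi\ge p\phi-C.
\end{equation}

The characteristics $(X,V)(t;x,v)$ solve $\dot X=V$, $\dot V=-\nabla\phi(X)$ and start from $(x,v)$ at $t=0$. They form a $C^1$ flow which preserves Lebesgue measure and the energy $H=\frac12|v|^2+\phi(x)$. By a \emph{solution} of \eqref{BE} we mean a Borel function $F\ge0$ which satisfies the equation in integral form along every characteristic, and which on each compact time interval is bounded by $Ce^{-\delta H}$ for some $C,\delta>0$.

\subsection{Maxwellian solutions}
Let $\CJ$ be the space of functions
\[
\chi=\chi_0(t,x)+\chi_1(t,x)\cdot v+\tfrac12\chi_2(t,x)|v|^2
\]
on $\R\times\R^6$ which have locally integrable coefficients and satisfy $D\chi=0$ in distributions. It is finite-dimensional by Lemma \ref{lem.J}, and $\int F\chi\dd x\dd v$ is conserved for each $\chi\in\CJ$. We call $\M=e^{-\chi}$ a \emph{trapped Maxwellian} if $\chi\in\CJ$ and $\chi\ge\delta H-C$ for some $\delta,C>0$. Every trapped Maxwellian solves the Boltzmann equation.

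The static equilibria $Ze^{-\beta H}$, with $Z,\beta>0$, are always of this kind. An axially symmetric potential also has rotating ones. For $\phi=\frac12|x|^2$ there are in addition oscillating ones, such as
\[
\exp\big\{-\sigma_1|x\cos t-v\sin t|^2-\sigma_2|x\sin t+v\cos t|^2\big\},\qquad\sigma_1,\sigma_2>0.
\]
See \cite{GMRT} for these ``breathers'' and \cite{Lob} for their observation in cold atoms.

\subsection{Main results}

\begin{theorem}\label{thm1}
Assume \eqref{kernel} and \eqref{trap}, and let $\M_*$ be a trapped Maxwellian. There are numbers $0<\ka_*<\theta_*<1$, depending only on $\phi$ and $\M_*$, with the following property. Given
\[
\theta_*<\theta<1,\qquad 1<\la<\theta/\ka_*,\qquad A\ge1,
\]
there are $\eps,C,c>0$ such that for every Borel function $F_0$ with
\begin{equation}\label{data}
0\le F_0\le A\,\M_*(0)^\theta,\qquad\|F_0-\M_*(0)\|_{L^1}\le\eps,
\end{equation}
problem \eqref{BE} has a unique global solution $F$. Exactly one trapped Maxwellian $\M$ satisfies
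\begin{equation}\label{match}
\int_{\R^6}\big(F_0-\M(0)\big)\eta(0)\dd x\dd v=0\qquad\text{for all }\eta\in\CJ,
\end{equation}
and for all $t\ge0$ and all $x,v$,
\begin{equation}\label{decay}
|F(t,x,v)-\M(t,x,v)|\le C(1+t)^{-\la}e^{-cH}.
\end{equation}
Moreover, $\sup_{t\ge0}\|F(t)-\M_*(t)\|_{L^1}\to0$ as $\|F_0-\M_*(0)\|_{L^1}\to0$ within the class \eqref{data}. If $\M_*=Ze^{-\beta H}$, one can take $\ka_*=2/(p+2)$.
\end{theorem}

The constant $A$ is arbitrary, and no positive lower bound on $F_0$ is needed. For example, the compactly supported data $\M_*(0)\one_{\{H\le R\}}$ are allowed for large $R$. The reference state may rotate or breathe with any amplitude.

In the static case, \eqref{decay} holds for every exponent below $\theta(p+2)/2$. This number cannot be increased in general, and in particular exponential relaxation can fail.

\begin{theorem}\label{thm2}
Suppose in addition that the ranges of the $P_j$ are mutually orthogonal, that $p_1=p$, and that $P_1$ has rank at least two. Let $\M_*=e^{-H}$, $\theta\in(\theta_*,1)$ and $\la'>\theta(p+2)/2$. If $\eps>0$ is small enough, the solution with $F_0=e^{-H}+\eps e^{-\theta H}$ satisfies
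\[
\|F(t)-\M(t)\|_{L^1}\ge t^{-\la'}\qquad\text{for all large }t.
\]
\end{theorem}

\subsection{Known results on confined gases}
For a gas in a bounded container, Desvillettes and Villani \cite{DV} proved convergence to equilibrium under a priori regularity bounds. Guo \cite{Guo} constructed exponentially relaxing solutions near a Maxwellian by an $L^2$--$L^\infty$ method which goes back to Vidav \cite{Vi}. Smallness of the amplitude was replaced by smallness of integral quantities by Duan, Huang, Wang and Yang \cite{DHWY} on the torus and in the whole space, by Duan and Wang \cite{DW} for diffusely reflecting walls, and by Duan, Ko and Lee \cite{DKL} for specular walls. Zhu \cite{Zhu} recently treated hard spheres in one space dimension, without a force and without any smallness. See \cite{HJKLP,Lee} for other recent work on large data.

With an external force, nonlinear stability is known for small potentials \cite{UYZ} and for large bounded potentials \cite{Kim,WW}. In these settings the equilibrium density has a positive lower bound, and so does the collision frequency.

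For potentials which grow at infinity, most of the theory is linear. The hypocoercivity theorems of \cite{DMS,DLi,CDH} give exponential decay, and \cite{CDH} classifies the undamped modes. They concern collision operators which do not depend on $x$. The true linearization of \eqref{BE} at $e^{-H}$ carries the factor $e^{-\phi}$; for linear results with unbounded potentials see also Tabata \cite{Ta}. On the nonlinear side, Bosi and C\'aceres \cite{BC} studied the BGK model. The closest result is that of Cao, He and Ji \cite{CHJ}, who proved the stability of the time-periodic Maxwellians for the \emph{Landau} equation in the isotropic harmonic trap. For the Boltzmann equation the question was, to our knowledge, open even for $\phi=\frac12|x|^2$ and small smooth perturbations.

\subsection{Strategy of the proof}\label{sec.str}
Write $f=F-\M$, and let $a(t,x)$ be the size of the density of $\M$.

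\medskip\noindent(a) \emph{General strategy.} We take three ideas from Duan and Wang \cite{DW}. The whole loss term is kept in the damping. The gain term is bounded pointwise by an $L^\infty_v$ norm times an $L^2_v$ norm. Finally, the mild formula is inserted into this velocity norm, so that smallness in phase space controls it at every point $x$. This gives a Gronwall inequality which is linear in the amplitude. In \cite{DW} the argument is run up to a finite time, after which the theorem of \cite{Guo} applies. No such theorem is available here, and we run the bootstrap for all time.

\medskip\noindent(b) \emph{Damping along orbits.} A perturbation of size $\M^b$, $b<1$, produces a gain term of relative size $a^b$. Far from the center this exceeds the damping rate $a$, however small the perturbation is. An extra factor $(1+t)^{-s}$ with $s>1-b$ repairs this, because $a^b(1+t)^{-s}$ is at most $a$ plus an integrable function of $t$. This decay has to be propagated without loss in the exponent $b$. Two facts make it possible. By a virial inequality, an orbit of high energy collides mostly where it is fast, and there the loss dominates the linear gain. By recurrence, an orbit which has once met density $a$ keeps returning to comparable densities.

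\medskip\noindent(c) \emph{$L^1_{x,v}$ estimate.} On bounded time intervals, smallness comes from the data. At large times it comes from a rigidity theorem for the linearized equation, which we prove by compactness and the $H$-theorem, in the spirit of \cite{Guo}.

\medskip\noindent(d) \emph{$L^\infty_xL^2_v$ and $L^\infty_{x,v}$ estimates.} The iteration in (a) bounds the velocity norms of $f$ independently of the assumed amplitude. This restores the damping and closes the bootstrap.

\subsection{Prospects}
In the proof of Theorem \ref{thm1}, the form \eqref{trap} is used only through \eqref{growth} and the recurrence Lemma \ref{lem.rec}. We do not treat potentials whose dynamics remain chaotic at arbitrarily large distances. Subquadratic potentials, soft interactions and heavier tails $\theta\le\theta_*$ are also left open. Our $\theta_*$ is close to $1$ and is not claimed to be optimal. Since compactness is used, $\eps$ is not explicit.

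\subsection{Arrangement of the paper}
Section \ref{sec2} describes $\CJ$ and estimates the collision terms. Section \ref{sec3} treats the orbits and the linearized equation. Local existence is shown in Section \ref{sec4} and the a priori estimates in Section \ref{sec5}. Both theorems are proved in Section \ref{sec6}. The classical facts that we quote are stated in Section \ref{sec7}.

\subsection{Notations}
We write $\br\xi=(1+|\xi|^2)^{1/2}$ and $L^1=L^1(\R^6)$. Positive constants $C,c$ may change between occurrences, and $f\approx g$ means $cg\le f\le Cg$. In a time integral along a characteristic, all functions are evaluated on that characteristic.

\section{Preliminaries}\label{sec2}

\subsection{Conserved quantities}
The computation in the next lemma is Boltzmann's; see also \cite{CDH}.

\begin{lemma}\label{lem.J}
The space $\CJ$ has finite dimension $d$. Each $\chi\in\CJ$ has the form
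\[
\chi=\beta(t)H+l(t,x)\cdot v+q(t,x),
\]
where $l$ and $q$ are polynomials in $x$ of degrees at most one and two. All coefficients are smooth in $t$ and bounded by $C\|\chi\|$, where $\|\chi\|^2:=\int\chi(t)^2e^{-H}\dd x\dd v$ does not depend on $t$. In particular,
\begin{equation}\label{Jbound}
|\chi|\le C\|\chi\|(1+H).
\end{equation}
The shifts $U_\sigma\chi=\chi(\sigma+\cdot)$ are isometries of $\CJ$, and there are real $\Omega_1,\dots,\Omega_d$ with
\begin{equation}\label{shift}
\|U_\sigma-{\rm Id}\|\le2\pi\max_i{\rm dist}(\Omega_i\sigma,\Z).
\end{equation}
\end{lemma}

\begin{proof}
The terms of degrees three, two and one in $v$ in the equation $D\chi=0$ give
\[
\nabla\chi_2=0,\qquad\nabla\chi_1+(\nabla\chi_1)^T=-\partial_t\chi_2\,{\rm Id},\qquad\nabla(\chi_0-\chi_2\phi)=-\partial_t\chi_1.
\]
The second derivatives of a vector field are combinations of the first derivatives of its symmetric gradient. Hence $\nabla^2\chi_1=0$ and $\nabla^3(\chi_0-\chi_2\phi)=0$. So for almost every $t$, $\chi(t)$ lies in the finite-dimensional space $\mathcal V$ of functions $\beta H+l(x)\cdot v+q(x)$ with the stated degrees.

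Since $\chi$ is transported by the flow, it has a representative which is continuous in $t$ with values in $L^1_{\rm loc}$, and hence in $\mathcal V$. This representative is determined by $\chi(0)$, and its $L^2(e^{-H})$ norm is constant in time. The bounds follow from the equivalence of norms on $\mathcal V$ and from \eqref{growth}. Finally, $U_\sigma$ is a continuous one-parameter group of isometries of a Euclidean space, so it has a skew-symmetric generator. This gives \eqref{shift} and the smoothness in $t$.
\end{proof}

\subsection{Reformulation}
Let $\M_*=e^{-\chi_*}$, and let $\CU\subset\CJ$ be the closed $\rho$-neighborhood of $\{U_\sigma\chi_*:\sigma\in\R\}$. It is compact and invariant under shifts. By \eqref{Jbound}, if $\rho$ is small then $\chi\ge\delta H-C$ on $\CU$ with common constants. We shall decrease $\rho$ once more in Lemma \ref{lem.vir}. \emph{All constants below are uniform in $\chi\in\CU$.}

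For $\chi\in\CU$, complete the square in $v$. With a sufficiently large constant $C_0$, the same for all $\chi\in\CU$, we can write
\begin{equation}\label{defE}
E:=\chi+C_0=\Phi(t,x)+\tfrac12|\xi|^2,\qquad\xi:=\sqrt{\beta(t)}\,\big(v-u(t,x)\big),\qquad\Phi\ge1.
\end{equation}
Put $a:=e^{-\Phi}$, so that $\M=e^{-\chi}=e^{C_0}a\,e^{-|\xi|^2/2}$. The function $E$ is constant along characteristics. By Lemma \ref{lem.J}, $\beta\approx1$, the field $u$ is affine in $x$, and $\Phi-\beta\phi$ is a polynomial in $x$ of degree at most two. Their coefficients are bounded. Therefore
\begin{equation}\label{comp}
E\approx1+H,\qquad\Phi\approx1+\phi,\qquad\br x^2+|\nabla_x\Phi|\le C\Phi.
\end{equation}
Since $\Phi=\min_vE$ and the minimizer satisfies $|u|^2\le C\Phi$, \eqref{Jbound} also gives
\begin{equation}\label{close}
|\tilde\Phi-\Phi|\le C\|\tilde\chi-\chi\|\,\Phi,\qquad|\tilde E-E|\le C\|\tilde\chi-\chi\|\,E\qquad(\chi,\tilde\chi\in\CU).
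\end{equation}

Set $Kf:=Q_+(\M,f)+Q_+(f,\M)-\M\nu[f]$. For $F=\M+f$, equation \eqref{BE} can be written in either of the forms
\begin{align}
Df+\nu[F]f&=Kf+Q_+(f,f),\label{formF}\\
Df+\nu[\M]f&=Kf+Q(f,f).\label{formM}
\end{align}

\subsection{Pointwise estimates on collision terms}
For $0<b<1$ and $\ell\in\{2,3\}$, define the following functions of $(t,x)$:
\[
|f|_{b,\ell}:=\sup_vE^\ell e^{bE}|f|,\qquad|f|_b:=|f|_{b,3},\qquad\N_bf:=\|Ee^{bE}f\|_{L^2_v}.
\]
Let $w_b:=E^{-3}e^{-bE}$. Constants may depend on $b$. As $2E\ge\br\xi^2$, we have
\begin{equation}\label{easy}
\int\br\xi|f|\dd v\le C\N_bf\le C|f|_{b,2},\qquad\N_b(f\one_{\{E>R\}})\le\frac CR|f|_b.
\end{equation}
Estimate \eqref{gain} below is a version of \cite[Lemma 2.2]{DW} which keeps track of the density.

\begin{lemma}\label{lem.coll}
We have
\begin{gather}
E^\ell e^{bE}|Q_+(f,g)|\le Ca^b\br\xi^{-1}\big(|f|_{b,\ell}\,\N_bg+|g|_{b,\ell}\,\N_bf\big),\label{gain}\\
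|Kf|\le Ca\br\xi^{-1}w_b\,|f|_b,\label{K1}\\
|Kf|\le C\N_bf,\qquad|\nu[f]|\le C\br\xi\N_bf.\label{K2}
\end{gather}
There is a fixed kernel $k$ with $|k(\xi,\tilde\xi)|\le C(|\xi-\tilde\xi|^{-1}+\br{\tilde\xi})$ such that
\begin{equation}\label{Kker}
Kf(v)=a\beta^{-\gamma/2}\int k\big(\xi(v),\xi(\tilde v)\big)f(\tilde v)\dd\tilde v.
\end{equation}
Finally, there is $c_1>0$ such that whenever $F=\M+f\ge0$,
\begin{equation}\label{lower}
\nu[\M]\ge2c_1a,\qquad\nu[F]\ge2c_1a-C\N_bf.
\end{equation}
\end{lemma}

\begin{proof}
Fix $(t,x)$ and use $\xi$ as the velocity variable. This only introduces powers of $\beta$. By Proposition \ref{A1},
\[
|Q_+(f,g)(\xi)|\le C\int_{\R^3}\frac{|g(\xi+y)|}{|y|}\int_{y^\perp}|y+z|^{\gamma-1}|f(\xi+z)|\dd z\dd y,
\]
and the right side is symmetric in $f,g$. For $z\perp y$ we have $|y+z|^{\gamma-1}\le|z|^{\gamma-1}$. Splitting at $|z|=1$ gives
\begin{equation}\label{plane}
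\int_{y^\perp}|y+z|^{\gamma-1}e^{-b|\zeta+z|^2/2}\dd z\le C\qquad\text{for all }\zeta\in\R^3.
\end{equation}
Cauchy--Schwarz and $\int\br{\xi+y}^{-4}|y|^{-2}\dd y\le C\br\xi^{-2}$ give
\begin{equation}\label{pot}
\int\big(e^{bE}|g|\big)(\xi+y)\frac{\dd y}{|y|}\le C\br\xi^{-1}\N_bg.
\end{equation}
For $z\perp y$ we also have $E(\xi+y)+E(\xi+z)=E(\xi)+E(\xi+y+z)$. Hence
\[
(E^\ell e^{bE})(\xi)\le Ca^be^{-b|\xi+y+z|^2/2}\big(E(\xi+y)^\ell+E(\xi+z)^\ell\big)e^{bE(\xi+y)}e^{bE(\xi+z)}.
\]
In the term containing $E(\xi+z)^\ell$, bound $f$ by $|f|_{b,\ell}$ and apply \eqref{plane} and then \eqref{pot}. The other term is symmetric. This proves \eqref{gain}.

Next, $E(\xi)\le E(\xi+z)+\frac12|\xi+y|^2\le E(\xi+z)\br{\xi+y}^2$. Thus
\[
\M(\xi+y)w_b(\xi+z)\le Ca\,w_b(\xi)\br{\xi+y}^6e^{-(1-b)|\xi+y|^2/2}e^{-b|\xi+y+z|^2/2}.
\]
Integration in $z$ and then in $y$ bounds the two gain terms of $K$ as in \eqref{K1}. For the remaining term, use $|\M\nu[f]|\le Ca\br\xi e^{-|\xi|^2/2}\Phi^{-3}e^{-b\Phi}|f|_b$ and $E\le\Phi\br\xi^2$.

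To obtain \eqref{Kker}, place $f$ at $\xi+y$ in both gain terms and integrate $\M$ over the plane $y^\perp$, using \eqref{plane}. Then \eqref{K2} follows from \eqref{pot}, \eqref{easy} and \eqref{kernel}. Lastly, for $F\ge0$,
\[
\nu[F]\ge c\int\min\{1,|v-v_*|\}^\gamma F(v_*)\dd v_*\ge2c_1a-C\int|f|\dd v,
\]
which gives \eqref{lower}.
\end{proof}

\subsection{A change of variables}
The next lemma replaces the substitution $v\mapsto x-\tau v$ of the force-free case. A related device is used in \cite{Kim}.

\begin{lemma}\label{lem.cv}
Let $S,R>0$. Let $\sigma_n\ge0$ be uniformly bounded Borel functions on $[0,S]\times\R^3$ which tend to zero in $L^1_{\rm loc}$. Then
\[
\sup_{|x|\le R}\int_0^S\int_{|v|\le R}\sigma_n\big(\tau,X(-\tau;x,v)\big)\dd v\dd\tau\longrightarrow0.
\]
\end{lemma}

\begin{proof}
We first recall why conjugate times are isolated. The matrix $Y(\tau)=\partial_vX(-\tau;x,v)$ solves $Y''=-\nabla^2\phi(X)Y$ with $Y(0)=0$ and $Y'(0)=-{\rm Id}$. So $Y^TY'$ is symmetric and $\ker Y\cap\ker Y'=\{0\}$. At any time $\tau_0$, it follows that $Y'$ maps $\ker Y$ bijectively onto $({\rm ran}\,Y)^\perp$. Therefore $(\tau-\tau_0)^{-\dim\ker Y(\tau_0)}\det Y(\tau)$ has a nonzero limit as $\tau\to\tau_0$.

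It suffices to estimate the integral at points $x_n\to x$. The maps $\Psi_n(\tau,v)=(\tau,X(-\tau;x_n,v))$ converge in $C^1_{\rm loc}$ to the corresponding map $\Psi$ for $x$. By Fubini's theorem, $\det\nabla\Psi\ne0$ almost everywhere. Given $\delta>0$, choose a compact subset of the domain of integration on which $\det\nabla\Psi\ne0$ and whose complement has measure less than $\delta$. It is covered by finitely many balls on which, for large $n$, the map $\Psi_n$ is injective and $|\det\nabla\Psi_n|$ is bounded below. After changing variables, the integral over each ball tends to zero. The rest is at most $\delta\sup\sigma_n$.
\end{proof}

\section{Linear problem}\label{sec3}

\subsection{Damping along characteristics}
Along a given characteristic put
\[
J(t,\tau):=\exp\Big\{-c_1\int_\tau^ta\Big\},\qquad\tau\le t.
\]

\begin{lemma}\label{lem.vir}
There is $\ka_*\in(0,1)$ with the following property. For each $\ka\in(\ka_*,1)$, if $\rho$ is small enough, then along every characteristic
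\begin{equation}\label{vir}
J(t,\tau)\le C\exp\{-c(t-\tau)e^{-\ka E}\}.
\end{equation}
If $\M_*=Ze^{-\beta H}$, one can take $\ka_*=2/(p+2)$.
\end{lemma}

\begin{proof}
First let $\chi=\chi_*$, and put $G=x\cdot\nabla_v\chi$. Then $|G|\le CE$. Since $D\nabla_v\chi=-\nabla_x\chi$, we get from \eqref{defE}
\[
DG=v\cdot\nabla_v\chi-x\cdot\nabla_x\chi\le|\xi|^2+C\br x|\xi|-x\cdot\nabla\Phi.
\]
By \eqref{growth}, $p\ge2$ and the form of $\Phi-\beta\phi$, we have $x\cdot\nabla\Phi\ge2\Phi-C\br x$. Young's inequality and \eqref{comp} now give $DG\le C_1(E-\Phi)-\Phi+C$ for some $C_1>0$. Integration along a characteristic yields
\begin{equation}\label{avg}
\int_\tau^t\Phi\le(\ka_*E+C)(t-\tau)+CE
\end{equation}
with $\ka_*=C_1/(1+C_1)$. In the static case, use instead $D(x\cdot v)\le2H-(p+2)\phi+C$. This gives \eqref{avg} with $\ka_*=2/(p+2)$.

Inequality \eqref{avg} is invariant under shifts. By \eqref{close}, it holds on all of $\CU$ with $\ka$ in place of $\ka_*$ when $\rho$ is small. If $t-\tau\ge E$, Jensen's inequality gives $\int_\tau^ta\ge c(t-\tau)e^{-\ka E}$. If $t-\tau<E$, then $(t-\tau)e^{-\ka E}$ is bounded. In both cases \eqref{vir} follows.
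\end{proof}

\begin{lemma}\label{lem.rec}
Let $N:=2(d+6)$. Along every characteristic, for all $\tau\le t$,
\begin{equation}\label{rec}
\int_\tau^ta\ge cE^{-N}(t-\tau)\,a(\tau,X(\tau)).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Consider a complete orbit of the potential on the right of \eqref{trap}. Let $P$ be one of the projections. Then $y=PX$ moves in the central potential $\sum_{P_j=P}\alpha_j|y|^{p_j}$, with some energy $h\le H$. If $h=0$, then $y\equiv0$. Otherwise $\varrho=|y|^2$ solves
\[
\varrho''=4h-\Lambda(\varrho),\qquad\Lambda(\varrho):=\sum_{P_j=P}(2p_j+4)\alpha_j\varrho^{p_j/2}.
\]
Define $\varrho_*>0$ by $\Lambda(\varrho_*)=4h$. As $\Lambda$ is convex and $\Lambda(0)=0$,
\[
\frac{\Lambda(\varrho)-4h}{\varrho-\varrho_*}\ge\frac{4h}{\varrho_*}=:\Omega^2\qquad(\varrho\ge0,\ \varrho\ne\varrho_*).
\]
Unless $\varrho$ is constant, the point $(\Omega(\varrho-\varrho_*),\varrho')$ therefore turns around the origin with angular speed at least $\Omega$. The energy of this scalar oscillator is strictly increasing on rays, so the state repeats after one turn. In either case $\varrho$ has a period $T\in(0,2\pi/\Omega]$.

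The quantities $|y|$, $y\cdot y'$, $|y'|$ and $y\times y'$ agree at times $0$ and $T$. Hence $y(\cdot+T)=\mathcal Ry$, where $\mathcal R$ is a rotation of the plane of motion through some angle $2\pi\vartheta$, $0\le\vartheta<1$. For rectilinear motion, $\mathcal R=\pm{\rm Id}$. Suppose that both $\sigma/T$ and $\vartheta\sigma/T$ lie within $\delta$ of integers. If $n$ is the integer nearest to $\sigma/T$, then $n\vartheta$ lies within $2\delta$ of an integer. Since $T\sup|y'|\le\pi\sqrt{2\varrho_*}$, we obtain
\begin{equation}\label{almost}
|y(\tau+\sigma)-y(\tau)|\le\delta T\sup|y'|+4\pi\delta\sup|y|\le C\delta(1+H).
\end{equation}

\textbf{Step 2.} Suppose that $|X|>R_0$ on $(\tau,t)$, so that the characteristic is part of an orbit as in Step 1. There are at most three distinct projections. Collect their frequencies $1/T$ and $\vartheta/T$, together with the $\Omega_i$ of \eqref{shift}, into a vector $\mathbf\Omega\in\R^{d+6}$, adding zeros if necessary.

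We use Dirichlet's box principle. Let $L=\lceil E^2\rceil$, and cover $\R^{d+6}/\Z^{d+6}$ by $L^{d+6}$ closed cubes of side $1/L$. For one of them, the closed set of $\sigma\in[0,t-\tau]$ for which $\sigma\mathbf\Omega$ lies in the cube has measure at least $L^{-d-6}(t-\tau)$. Subtract the least element of this set. We get a set $\mathcal B\subset[0,t-\tau]$ of measure at least $cE^{-N}(t-\tau)$ on which every component of $\sigma\mathbf\Omega$ is within $E^{-2}$ of an integer.

For $\sigma\in\mathcal B$, \eqref{almost} and \eqref{shift} give
\[
|X(\tau+\sigma)-X(\tau)|+\|U_\sigma\chi-\chi\|\le C/E.
\]
By \eqref{comp}, $\log\Phi$ is Lipschitz in $x$. Using \eqref{close} and $\Phi\le E$, we conclude that
\[
\Phi(\tau+\sigma,X(\tau+\sigma))\le(1+C/E)\,\Phi(\tau,X(\tau))\le\Phi(\tau,X(\tau))+C.
\]
Integration of $a=e^{-\Phi}$ over $\tau+\mathcal B$ proves \eqref{rec} in this case.

\textbf{Step 3.} For a general characteristic, the times in $(\tau,t)$ at which $|X|>R_0$ form a countable union of disjoint open intervals. The left endpoint of each is either $\tau$ or a time with $|X|=R_0$. Whenever $|X|\le R_0$ we have $a\ge c\ge c\,a(\tau,X(\tau))$. Apply Step 2 on each interval, use this last bound on the remaining times, and add.
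\end{proof}

From now on,
\begin{equation}\label{defs}
s:=\frac1{8N},\qquad\theta_*:=1-(1-\ka_*)s\in(\ka_*,1).
\end{equation}

\begin{lemma}\label{lem.key}
Along every characteristic, for all $t\ge0$,
\begin{equation}\label{key}
\int_0^tJ(t,\tau)\,a\br\xi^{-1}\Big(\frac{1+t}{1+\tau}\Big)^{2s}\dd\tau\le CE^{-1/4}.
\end{equation}
Also $\int_{-\infty}^tJ(t,\tau)\,a\br\xi^{-1}\dd\tau\le CE^{-1/4}$ for all $t\in\R$.
\end{lemma}

\begin{proof}
If $\Phi\le(1+\ka)E/2$, then $|\xi|^2\ge(1-\ka)E$. Hence
\begin{equation}\label{split}
a\br\xi^{-1}\le CE^{-1/2}a+e^{-(1+\ka)E/2}.
\end{equation}
We bound $(1+t)/(1+\tau)$ by $t/\tau$. Splitting at $t/2$ and using \eqref{vir} gives
\[
\int_0^tJ(t,\tau)(t/\tau)^{2s}\dd\tau\le Ce^{\ka E}+Ct\exp\{-cte^{-\ka E}\}\le Ce^{\ka E}.
\]
So the last term of \eqref{split} contributes at most $Ce^{-(1-\ka)E/2}$.

For the other term, let $\tau_0=tE^{-N}/2$. On $[\tau_0,t]$ we have $(t/\tau)^{2s}\le2E^{1/4}$, and $\int Ja\dd\tau\le1/c_1$ because $\partial_\tau J=c_1aJ$. On $[0,\tau_0]$, Lemma \ref{lem.rec} gives
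\[
J(t,\tau)\,a\le a\exp\{-cE^{-N}ta\}\le CE^N/t,
\]
while $\int_0^{\tau_0}(t/\tau)^{2s}\dd\tau\le CtE^{-N+1/4}$. Thus $\int_0^tJa\,(t/\tau)^{2s}\dd\tau\le CE^{1/4}$, and \eqref{key} follows. For the last assertion, drop the time weight and use the invariance of $\CU$ under shifts.
\end{proof}

\subsection{Rigidity for the linearized equation}

\begin{proposition}\label{prop.rig}
Let $0<b<1$, $\chi_n\in\CU$ and $S_n\to\infty$. Let $\M_n$, $K_n$, $w_{b,n}$ be associated with $\chi_n$. Suppose that on $[-S_n,0]$
\[
Dh_n+\nu[\M_n]h_n=K_nh_n+r_n
\]
along characteristics, that $|h_n|\le w_{b,n}$ and $\sup|r_n|\to0$, and that
\begin{equation}\label{orth}
\int h_n(t)\eta(t)\dd x\dd v=0\qquad\text{for all }t\text{ and all }\eta\in\CJ.
\end{equation}
Then $\|h_n(0)\|_{L^1}\to0$.
\end{proposition}

\begin{proof}
It suffices to prove this along a subsequence of an arbitrary subsequence.

\textbf{Step 1.} \emph{Compactness.} We may assume that $\chi_n\to\chi\in\CU$ and that $h_n\to h$ weakly-$*$ in $L^\infty$ on bounded time intervals. The functions
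\[
(\partial_t+v\cdot\nabla_x)h_n-{\rm div}_v(h_n\nabla\phi)
\]
are uniformly bounded. By Proposition \ref{A3}, $\int(h_n-h)\zeta(v)\dd v\to0$ in $L^1_{\rm loc}$ of $(t,x)$ for each $\zeta\in C_c^\infty$.

It follows that $K_nh_n\to Kh$ in $L^1_{\rm loc}$ of $(t,x,v)$. Indeed, large $\tilde v$ contribute uniformly little in \eqref{Kker}, because $|h_n|\le Ce^{-cH}$. The kernels of $K_n$ converge to that of $K$ in $L^1_{\rm loc}$ of $(t,x,v,\tilde v)$, since $k\in L^1_{\rm loc}$ and $a_n,\beta_n,u_n$ converge locally uniformly. On bounded sets, the limiting kernel is an $L^1$ limit of finite sums of products $\zeta_1(t,x,v)\zeta_2(\tilde v)$ of test functions, and for these the convergence has just been shown.

On the invariant set $\{H\le R\}$ we have $\nu[\M_n]\ge c_R>0$, and $\nu[\M_n]\to\nu[\M]$ uniformly. Apply Duhamel's formula on $[t-S,t]$, let $n\to\infty$, and then let $S\to\infty$. The flow preserves measure and the tails $\{H>R\}$ are uniformly small. So, after modification of $h$ on a null set, $h_n(t)\to h(t)$ in $L^1$ for every $t\le0$, and
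\begin{equation}\label{ancient}
h(t)=\int_{-\infty}^t\exp\Big\{-\int_\tau^t\nu[\M]\Big\}Kh\dd\tau
\end{equation}
along almost every characteristic. The limit satisfies \eqref{orth} and $|h|\le w_b$ almost everywhere. Notice that this step uses the equation only along almost every characteristic.

\textbf{Step 2.} \emph{Improvement of the tail.} This is an elementary instance of the factorization idea of \cite{GMM}. By \eqref{K1}, \eqref{lower} and Lemma \ref{lem.key}, there is $E_0$ with the following property. If $|h|\le A_1w_{3/4}+A_2w_b$, then on $\{E>E_0\}$ the right side of \eqref{ancient} is bounded in modulus by $\frac12(A_1w_{3/4}+A_2w_b)$. Choose $C_2$ such that $w_b\le C_2w_{3/4}$ on $\{E\le E_0\}$. Induction gives $|h|\le C_2w_{3/4}+2^{-j}w_b$ for every $j$. Hence
\begin{equation}\label{tail}
|h|\le C_2w_{3/4},\qquad h^2/\M\le Ce^{-E/2}.
\end{equation}

\textbf{Step 3.} \emph{The $H$-theorem.} Put $\mathcal E(t)=\int h(t)^2\M(t)^{-1}\dd x\dd v$. By \eqref{tail} it is bounded, and since $D\M=0$,
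\[
\mathcal E(t)-\mathcal E(\tau)=-2\int_\tau^t\int\frac h\M\big(\nu[\M]h-Kh\big)\dd x\dd v\dd t'.
\]
By Proposition \ref{A2}, $\mathcal E$ is nonincreasing. Apply Step 1 to the translates $h(\cdot-j)$, $j\to\infty$, on each half-line $(-\infty,T]$, and take a diagonal subsequence. The limit $h_\infty$ solves the equation linearized at a trapped Maxwellian $\M_\infty$ for all $t\in\R$, and it satisfies \eqref{orth} and \eqref{tail}. By dominated convergence,
\[
\int h_\infty(t)^2\M_\infty(t)^{-1}\dd x\dd v=\mathcal E(-\infty)\qquad\text{for every }t.
\]
Thus $h_\infty$ does not dissipate. By Proposition \ref{A2}, $\eta:=h_\infty/\M_\infty$ is a combination of $1,v,|v|^2$ for almost every $(t,x)$, and its linearized collision term vanishes. Therefore $D\eta=0$, that is, $\eta\in\CJ$. Now \eqref{orth} gives $\mathcal E(-\infty)=\int h_\infty\eta\dd x\dd v=0$. Monotonicity yields $h(0)=0$, as required.
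\end{proof}

\section{Local-in-time existence}\label{sec4}

\begin{theorem}\label{thm.loc}
Let $\chi\in\CU$ and $0<b<1$. Suppose that $F(t_0)\ge0$ is a given Borel function with $\sup_x|F(t_0)|_b\le m$. Then there is a solution on $[t_0,t_0+c/m]$ with $|F|_b\le2m$, where $c$ does not depend on $t_0$ or $m$. Any two solutions with the same data coincide. Every solution conserves $\int F\eta\dd x\dd v$ for all $\eta\in\CJ$.
\end{theorem}

\begin{proof}
Starting from $F^0=0$, solve
\[
DF^{n+1}+\nu[F^n]F^{n+1}=Q_+(F^n,F^n)
\]
along characteristics, with the given data. All iterates are nonnegative. Write $\|G(t)\|_\ell=\sup_x|G(t)|_{b,\ell}$. The weights are constant along characteristics, so \eqref{gain} and \eqref{easy} give
\[
\|F^{n+1}(t)\|_3\le m+C(t-t_0)\sup_{[t_0,t]}\|F^n\|_3^2.
\]
Hence $\|F^n\|_3\le2m$ on an interval of length $c/m$. For $n\ge1$, the differences $G^n=F^{n+1}-F^n$ have zero data and satisfy
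\[
DG^n+\nu[F^n]G^n=Q_+(G^{n-1},F^n)+Q_+(F^{n-1},G^{n-1})-F^n\nu[G^{n-1}].
\]
By \eqref{gain}, \eqref{K2} and $\br\xi\le2E$, the right side has $\|\cdot\|_2$ norm at most $Cm\|G^{n-1}\|_2$. For small $c$ the iterates therefore converge uniformly in this norm, and their limit is a solution.

Any two solutions have finite $\|\cdot\|_3$ norm on a compact time interval if $b$ is small enough. The same estimate, applied to their difference, proves uniqueness. Conservation follows by integrating $D(F\eta)=\eta Q(F,F)$ and using Proposition \ref{A2}.
\end{proof}

\section{A priori estimates}\label{sec5}

Let $\theta$ and $\la$ be as in Theorem \ref{thm1}. By \eqref{defs} and $\la<\theta/\ka_*$, we can choose $\ka\in(\ka_*,1)$ close to $\ka_*$, and then $b_1,\theta_0$, such that
\begin{equation}\label{param}
\max\{1-s,\ \ka(\la-s)\}<b_1,\qquad b_1+\ka s<\theta_0<\theta.
\end{equation}
Fix $\CU$ according to Lemma \ref{lem.vir}. Put $b_2:=b_1-\ka(\la-s)\in(0,b_1)$ and
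\begin{equation}\label{defW}
\begin{aligned}
W&:=\min\big\{(1+t)^{-s}w_{b_1},\ (1+t)^{-\la}w_{b_2}\big\}\\
&\phantom{:}=(1+t)^{-s}w_{b_1}\max\big\{1,(1+t)e^{-\ka E}\big\}^{s-\la}.
\end{aligned}
\end{equation}
Note that $W\ge(1+t)^{-\la}w_{b_1}$. Between times $\tau\le t$ on a characteristic, the maximum in \eqref{defW} grows by a factor of at most $1+(t-\tau)e^{-\ka E}$. So \eqref{vir} gives
\begin{equation}\label{Wratio}
J(t,\tau)W(\tau)\le C\Big(\frac{1+t}{1+\tau}\Big)^sW(t).
\end{equation}
It also gives $J(t,0)\le Ce^{\ka sE}(1+t)^{-s}$. Since $e^{(\ka s-\theta_0)E}\le Cw_{b_1}=CW(0)$, we obtain
\begin{equation}\label{Wdata}
J(t,0)^2e^{-\theta_0E}\le CW(t).
\end{equation}

In this section we consider sequences $\chi_n\in\CU$ and solutions $F_n=\M_n+f_n$ on $[0,T_n]$, with arbitrary finite $T_n$. We assume that $f_n$ satisfies \eqref{orth} and that, for a given $A_0$,
\begin{equation}\label{seq}
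|f_n(0)|\le A_0e^{-\theta_0E},\qquad\|f_n(0)\|_{L^1}\to0.
\end{equation}
Our a priori assumption is
\begin{equation}\label{apriori}
m_n(T_n)\le\bar m,\qquad\text{where }m_n(t):=\sup_{0\le\tau\le t}\,\sup_{x,v}\frac{|f_n|}{W}.
\end{equation}
Here $E$, $W$ and the other quantities are those of $\chi_n$, and we often omit the index $n$. Constants $C$ may depend on $A_0$ \emph{but not on $\bar m$}. Constants $\bar C$ may also depend on $\bar m$. Neither kind depends on $n$.

\subsection{Estimate in $L^1_{x,v}$}

\begin{lemma}\label{lem.L1}
We have $\sup_{0\le t\le T_n}(1+t)^\la\|f_n(t)\|_{L^1}\to0$.
\end{lemma}

\begin{proof}
Take any $t_n\in[0,T_n]$. After passing to a subsequence, there are two cases.

\emph{Case 1: $t_n\le T$ for some $T$.} We have $\|Q_+(f,g)\|_{L^1_v}\le C\|\br\xi f\|_{L^1_v}\|\br\xi g\|_{L^1_v}$, and the same bound holds for $g\nu[f]$. By \eqref{apriori}, the right side of \eqref{formF} has $L^1$ norm at most
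\[
\bar C\|\br\xi f\|_{L^1}\le\bar C\big(R\|f\|_{L^1}+e^{-cR^2}\big)\qquad\text{for all }R\ge1.
\]
As $\nu[F]\ge0$, Gronwall's inequality gives
\[
\|f_n(t_n)\|_{L^1}\le e^{\bar CRT}\big(\|f_n(0)\|_{L^1}+\bar CTe^{-cR^2}\big).
\]
Let $n\to\infty$ and then $R\to\infty$.

\emph{Case 2: $t_n\to\infty$.} Put $h_n(t)=(1+t_n)^\la f_n(t_n+t)$ for $-t_n/2\le t\le0$, and replace $\chi_n$ by $U_{t_n}\chi_n\in\CU$. Then $|h_n|\le2^\la\bar m\,w_{b_2}$. By \eqref{formM}, $h_n$ solves the linearized equation with the error
\[
r_n=(1+t_n)^{-\la}Q(h_n,h_n).
\]
This tends to zero uniformly by Lemma \ref{lem.coll}. Proposition \ref{prop.rig}, applied to $h_n/(2^\la\bar m)$, gives $\|h_n(0)\|_{L^1}\to0$.
\end{proof}

\subsection{Estimate in $L^\infty_xL^2_v$}
The point of the next lemma is that its constant does not involve $\bar m$.

\begin{lemma}\label{lem.N}
For all sufficiently large $n$, on $[0,T_n]\times\R^3$,
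\begin{equation}\label{Nbound}
\N_{b_1}f_n\le C(1+t)^{-s},\qquad\N_{b_2}f_n\le C(1+t)^{-\la}.
\end{equation}
\end{lemma}

\begin{proof}
Write $f=f^\flat+g$, where $Df^\flat+\nu[\M]f^\flat=0$ and $f^\flat(0)=f(0)$. By \eqref{lower} and \eqref{Wdata}, $|f^\flat|\le CW$. So $f^\flat$ satisfies \eqref{Nbound}, and $|g|\le\bar CW$. By \eqref{easy}, we can fix $R$, depending on $\bar m$, such that $g\one_{\{E>R\}}$ satisfies \eqref{Nbound} with constant $1$. For $b\in\{b_1,b_2\}$ we have
\[
\big(\N_b(g\one_{\{E\le R\}})\big)^2\le\bar C(1+t)^{-\la}\int_{E\le R}|g|\dd v.
\]
It is therefore enough to show that
\begin{equation}\label{goal}
\sup_{t\le T_n}\,\sup_x\,(1+t)^\la\int_{E\le R}|g_n|\dd v\longrightarrow0.
\end{equation}

Let $\sigma_n(t,x)=(1+t)^\la\N_{b_2}f_n\le\bar C$. Splitting at $E=R_1$ gives
\[
\sigma_n^2\le\frac{\bar C}{R_1^2}+\bar C_{R_1}(1+t)^\la\int|f_n|\dd v\qquad\text{for all }R_1\ge1.
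\]
By Lemma \ref{lem.L1}, $\sigma_n(t,\cdot)\to0$ in $L^1_{\rm loc}(\R^3)$, uniformly in $t\le T_n$.

The function $g$ has zero data and solves $Dg+\nu[\M]g=Kf+Q(f,f)$. By Lemma \ref{lem.coll} and \eqref{apriori}, the right side is bounded by $\bar C\N_{b_2}f$. On $\{E\le R\}$ we have $\nu[\M]\ge c_R:=2c_1e^{-R}$. Using $1+t\le(1+t-\tau)(1+\tau)$, we find on this set
\[
(1+t)^\la|g_n(t,x,v)|\le\bar C\int_0^te^{-c_R\tau}(1+\tau)^\la\,\sigma_n\big(t-\tau,X(-\tau;x,v)\big)\dd\tau.
\]
Here $x$ and $v$ range over a fixed bounded set. Integrate in $v$ at arbitrary times $t=t_n$. The part $\tau>S$ is uniformly small for large $S$. The part $\tau\le S$ tends to zero uniformly in $x$, by Lemma \ref{lem.cv} applied to $\sigma_n(t_n-\tau,\cdot)\one_{\{\tau\le t_n\}}$. This proves \eqref{goal}.
\end{proof}

\subsection{Estimate in $L^\infty_{x,v}$}

\begin{lemma}\label{lem.inf}
There is $m_*$, independent of $\bar m$ and of the sequence, such that $m_n(T_n)\le m_*$ for all sufficiently large $n$.
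\end{lemma}

\begin{proof}
Take $n$ so large that \eqref{Nbound} holds. Since $\la>1$, \eqref{lower} gives
\[
\exp\Big\{-\int_\tau^t\nu[F]\Big\}\le CJ(t,\tau)^2.
\]
Duhamel's formula for \eqref{formF}, together with \eqref{Wratio} and \eqref{Wdata}, now yields
\begin{equation}\label{duh}
\frac{|f(t)|}{W(t)}\le C+C\int_0^tJ(t,\tau)\Big(\frac{1+t}{1+\tau}\Big)^s\,\frac{|Kf|+|Q_+(f,f)|}{W}\dd\tau=:C+I_1+I_2
\end{equation}
along every characteristic.

\emph{Estimate on $I_1$.} Using \eqref{K1} with $b_1$ and with $b_2$, we get $|Kf|\le Ca\br\xi^{-1}m(\tau)W$. By Lemma \ref{lem.key}, $I_1\le CE^{-1/4}m(t)$. So there is $E_0$, independent of $\bar m$, such that $I_1\le m(t)/2$ when $E\ge E_0$. When $E\le E_0$, we use \eqref{K2} and \eqref{Nbound} instead:
\[
|Kf|\le C(1+\tau)^{-\la}\le Ca\br\xi^{-1}W.
\]
Lemma \ref{lem.key} then gives $I_1\le C$. Thus $I_1\le C+m(t)/2$ in all cases.

\emph{Estimate on $I_2$.} We claim that at time $\tau$
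\begin{equation}\label{Qbound}
|Q_+(f,f)|\le Ca^{b_1}\br\xi^{-1}(1+\tau)^{-s}m(\tau)\,W.
\end{equation}
If $1+\tau\le e^{\ka E}$, then $W=(1+\tau)^{-s}w_{b_1}$, and the claim follows from \eqref{gain} with $b=b_1$ and from \eqref{Nbound}. Otherwise $W=(1+\tau)^{-\la}w_{b_2}$, and the same estimates with $b=b_2$ give
\[
|Q_+(f,f)|\le Ca^{b_2}\br\xi^{-1}(1+\tau)^{-\la}m(\tau)\,W.
\]
In this case $(1+\tau)^{s-\la}\le e^{-\ka(\la-s)\Phi}=a^{b_1-b_2}$, so \eqref{Qbound} holds again.

Let $q=1/(1-b_1)$, and apply H\"older's inequality with exponents $1/b_1$ and $q$. Since $b_1>1/2$, $J\le1$ and $\br\xi\ge1$,
\[
I_2\le C\Big(\int_0^tJa\br\xi^{-1}\Big(\frac{1+t}{1+\tau}\Big)^{2s}\dd\tau\Big)^{b_1}\Big(\int_0^t\frac{m(\tau)^q}{(1+\tau)^{sq}}\dd\tau\Big)^{1/q}.
\]
The first factor is bounded by Lemma \ref{lem.key}.

Take the supremum in \eqref{duh} and absorb $m(t)/2$. We arrive at
\[
m(t)^q\le C+C\int_0^t(1+\tau)^{-sq}m(\tau)^q\dd\tau.
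\]
By \eqref{param}, $sq>1$. Gronwall's inequality therefore bounds $m(t)$ by a constant independent of $t$ and of $\bar m$.
\end{proof}

\section{Global-in-time existence and rate of convergence}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\ka_*$ from Lemma \ref{lem.vir}, $\theta_*$ from \eqref{defs}, and the other parameters from Section \ref{sec5}.

\textbf{Step 1.} \emph{The limiting Maxwellian.} Consider the map which sends $\chi\in\CJ$ to the linear form $\eta\mapsto\int e^{-\chi(0)}\eta(0)\dd x\dd v$ on $\CJ$. It is $C^1$ near $\chi_*$. Its differential there is the negative definite form $-\int\M_*(0)\eta(0)\tilde\eta(0)\dd x\dd v$. By \eqref{data} and Cauchy--Schwarz,
\[
\Big|\int(F_0-\M_*(0))\eta(0)\dd x\dd v\Big|\le C\eps^{1/2}\|\eta\|.
\]
For small $\eps$, the inverse function theorem gives $\M=e^{-\chi}$ satisfying \eqref{match}, with $\|\chi-\chi_*\|\le C\eps^{1/2}$ and hence $\chi\in\CU$. If a trapped Maxwellian $e^{-\tilde\chi}$ also satisfies \eqref{match}, then $\int(e^{-\chi}-e^{-\tilde\chi})(\chi-\tilde\chi)\dd x\dd v=0$ at $t=0$, which forces $\tilde\chi=\chi$.

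By \eqref{close} and $\theta_0<\theta$, we have $\theta\chi_*\ge\theta_0E-C$ for small $\eps$. So $f=F-\M$ satisfies $|f(0)|\le A_0e^{-\theta_0E}$, with $A_0$ independent of $\eps$. Moreover,
\begin{equation}\label{near}
\|f(0)\|_{L^1}+\sup_t\|\M(t)-\M_*(t)\|_{L^1}\le C\eps^{1/2}.
\end{equation}

\textbf{Step 2.} \emph{Continuation.} Let $[0,T_{\max})$ be the maximal interval given by Theorem \ref{thm.loc} with $b=b_1$. By conservation, $f$ satisfies \eqref{orth} there. The function $m(t)$ in \eqref{apriori} is finite and nondecreasing. For $\tau\le t\le T<T_{\max}$, equation \eqref{formF}, Lemma \ref{lem.coll} and $\nu[F]\ge0$ give
\[
m(t)\le\Big(\frac{1+t}{1+\tau}\Big)^\la m(\tau)+C_{T,F}(t-\tau).
\]
Thus $m$ is continuous. Increase $m_*$ in Lemma \ref{lem.inf}, if necessary, so that $m(0)\le m_*$ for all our data.

We claim that $m<2m_*$ on $[0,T_{\max})$ when $\eps$ is small. If not, there are data satisfying \eqref{data} with $\eps_n\to0$, and times $T_n$, such that $m_n(T_n)=2m_*$. This sequence satisfies \eqref{seq} and \eqref{apriori} with $\bar m=2m_*$, which contradicts Lemma \ref{lem.inf}.

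Hence $|F|_{b_1}$ stays bounded, and $T_{\max}=\infty$ by Theorem \ref{thm.loc}. The bound $|f|\le2m_*W$ and \eqref{comp} give \eqref{decay}. Uniqueness is part of Theorem \ref{thm.loc}. The assertion about $\sup_t\|F(t)-\M_*(t)\|_{L^1}$ follows from \eqref{near} and Lemma \ref{lem.L1}, because the times $T_n$ in that lemma are arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We follow particles on nearly circular orbits. Here $\ka_*=2/(p+2)$. Choose $\delta\in(0,\ka_*/3)$ so small that
\begin{equation}\label{del}
\theta(1+\delta)<1-\delta,\qquad\theta(1+\delta)<\la'(\ka_*-3\delta).
\end{equation}
For small $\eps$, Theorem \ref{thm1} applies with $A=2$ and some $\la>1$. By Step 1 above and \eqref{Jbound}, we may also assume that $\M\le Ce^{-(1-\delta)H}$.

Let $H_\infty=\frac12|v|^2+\sum_j\alpha_j|P_jx|^{p_j}$ and $\mathcal L=|P_1x\times P_1v|$. On $\{H_\infty\le h\}$ we have
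\[
\mathcal L^2\le2|P_1x|^2\big(h-\alpha_1|P_1x|^p\big).
\]
The right side is maximal exactly when $\alpha_1|P_1x|^p=\ka_*h$. Since $P_1$ has rank at least two, $\mathcal L^2$ attains this maximum, which we call $\mathcal L_h^2$. For $0<\delta'<\delta$, consider the nonempty open set
\[
\Sigma_h:=\{H_\infty<(1+\delta')h,\ \mathcal L>\mathcal L_h\}.
\]
It is the image of $\Sigma_1$ under the scaling $P_jx\mapsto h^{1/p_j}P_jx$, $v\mapsto h^{1/2}v$. So $|\Sigma_h|\ge|\Sigma_1|>0$ for $h\ge1$. By compactness at $h=1$, we can fix $\delta'$ such that
\[
h<H_\infty<(1+\delta)h,\qquad\alpha_1|P_1x|^p\ge(\ka_*-\delta)h\qquad\text{on }\Sigma_h.
\]
For large $h$, the closure of $\Sigma_h$ lies in $\{|x|>R_0\}$, where $H_\infty=H-\phi_0$ and $\mathcal L$ are conserved. Thus $\Sigma_h$ is invariant. By \eqref{decay}, on this set
\[
\nu[F]\le C\br v\big(e^{-(1-\delta)\phi}+(1+t)^{-\la}e^{-c\phi}\big)\le Ce^{-(\ka_*-3\delta)h}+C(1+t)^{-\la}.
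\]
Given a large $t$, define $h$ by $t=e^{(\ka_*-3\delta)h}$. Then $\int_0^t\nu[F]\le C$ along every characteristic in $\Sigma_h$. Since $Q_+(F,F)\ge0$,
\[
F(t)-\M(t)\ge c\,\eps\,e^{-\theta(1+\delta)h}-Ce^{-(1-\delta)h}\qquad\text{on }\Sigma_h.
\]
Integration over $\Sigma_h$ and \eqref{del} finish the proof.
\end{proof}

\section{Appendix}\label{sec7}

We state the three classical facts used above. The first is Carleman's representation; see \cite[Chapter 3]{Gl} or the proof of \cite[Lemma 2.2]{DW}.

\begin{proposition}\label{A1}
Under \eqref{kernel},
\[
Q_+(f,g)(v)=\int_{\R^3}\int_{y^\perp}\tilde B(y,z)\,g(v+y)f(v+z)\,\frac{\dd z\dd y}{|y|},
\]
where $\tilde B(y,z)=2|y+z|^\gamma|y|^{-1}B_0(|y|/|y+z|)\le C|y+z|^{\gamma-1}$. The measure $|y|^{-1}\dd z\dd y$ equals $\delta(y\cdot z)\dd y\dd z$ and is symmetric in $y$ and $z$.
\end{proposition}

The second concerns the collision invariants and the linearized $H$-theorem; see \cite[Chapters 3 and 7]{CIP}.

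\begin{proposition}\label{A2}
If $F$ has a Gaussian bound, then $Q(F,F)$ is orthogonal in $L^2_v$ to $1$, $v$ and $|v|^2$. If $\M$ is a Maxwellian in $v$ and $\int\br vh^2\M^{-1}\dd v<\infty$, then
\[
\int\frac h\M\big(\nu[\M]h-Kh\big)\dd v\ge0.
\]
Equality holds exactly when $h/\M$ is a linear combination of $1$, $v$ and $|v|^2$, and in that case $\nu[\M]h=Kh$.
\end{proposition}

The third is the local form of the averaging lemma of DiPerna and Lions \cite{DL}.

\begin{proposition}\label{A3}
Let $I$ be an open interval. Suppose that $h_n$, $G_n$ and $\mathbf G_n$ are bounded in $L^2_{\rm loc}(I\times\R^6)$ and that $(\partial_t+v\cdot\nabla_x)h_n=G_n+{\rm div}_v\mathbf G_n$. Then for every $\zeta\in C_c^\infty(\R^3)$, the averages $\int h_n\zeta\dd v$ are relatively compact in $L^2_{\rm loc}(I\times\R^3)$.
\end{proposition}

\end{document}
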